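\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Singular isoperimetric hypersurfaces in dimension $8$ and positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 8$, we construct a real analytic metric with positive curvature operator on $S^n$ in which the unique hypersurface of least area bisecting the volume is singular. The dimension $8$ is the lowest possible, and the singular set has the largest possible dimension, $n-8$. This hypersurface also realizes the min-max width, while every smooth closed embedded minimal hypersurface has strictly larger area.
\end{abstract}

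\maketitle

\section{Introduction and statement of main results}

We study the regularity of the solutions of the isoperimetric problem
\begin{equation}
\min\,\{P(F)\,:\,F\subset M,\ {\rm Vol}(F)=V\}
\label{iso}
\end{equation}
in a closed Riemannian manifold $(M,g)$ of dimension $n$. Here $P$ denotes the perimeter, and sets which differ by a null set are identified. The boundary of a minimizer is smooth away from a closed set of dimension at most $n-8$, which is empty when $n\leq7$, see \cite{GMT}, \cite{Mor}. The model singularity is Simons' cone
\[
C:=\{(x_1,x_2)\in\mathbb R^4\times\mathbb R^4\,:\,|x_1|=|x_2|\},
\]
which Bombieri, De Giorgi and Giusti \cite{BDG} proved to be area minimizing.

In Plateau's problem, a singularity can be forced by the boundary data. In (\ref{iso}) the hypersurface is free to move, and convexity of the ambient space strongly restricts its shape. This led Sternberg and Zumbrun \cite{SZ1}, \cite{SZ2} to conjecture that volume constrained minimizers in a convex domain of $\mathbb R^n$ are smooth in every dimension. Wang and Xia \cite{WX} proved this in a ball, and related conjectures are discussed by Jerison \cite{Jer}. For a closed manifold, the counterpart of convexity is positive sectional curvature, and the question becomes:

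\medskip
{\bf The regularity problem in positive curvature:} {\em Does positive sectional curvature exclude the singularities of the solutions of (\ref{iso}), at least in the first dimensions in which the general theory allows them?}
\medskip

Without a curvature condition, singular examples are known. Smale \cite{Sma} constructed singular homologically area minimizing hypersurfaces, and Niu \cite{Niu} obtained the first singular isoperimetric regions. Marshall-Stevens and Niu produced such regions, for suitable metrics, in every closed orientable manifold of dimension at least $8$ \cite{MN1}, and then examples with nonzero mean curvature \cite{MN2}. These constructions do not control the sign of the curvature.

We answer the question in the negative, in every dimension $n\geq8$ and under a stronger curvature condition.

\begin{theorem}\label{main1}
Let $n\geq8$. There exist a real analytic metric $g$ on $S^n$ with positive curvature operator, and a domain $E\subset S^n$, with the following properties.
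\begin{itemize}
\item[(i)] $E$ and its complement are the only solutions of (\ref{iso}) for $V=\frac12{\rm Vol}(S^n,g)$.
\item[(ii)] $\Sigma:=\partial E$ is a minimal hypersurface whose singular set is a sphere $S^{n-8}$. At each point of this sphere, its tangent cone is $C\times\mathbb R^{n-8}$.
\end{itemize}
\end{theorem}

In particular, $S^8$ carries a metric of positive sectional curvature whose optimal bisection has two singular points. The metric is explicit, see section~\ref{se:3}.

The same example answers a question about min-max theory.

\begin{definition}
A {\em sweepout} of $M$ is a path $(F_\tau)_{\tau\in[0,1]}$ of sets of finite perimeter, continuous in $L^1$, with $F_0=\emptyset$ and $F_1=M$. The {\em width} $W(M,g)$ is the infimum of $\sup_\tau P(F_\tau)$ over all sweepouts.
\end{definition}

In positive Ricci curvature, the min-max hypersurface has been studied in all dimensions by Zhou \cite{Zho}. Chodosh, Liokumovich and Spolaor \cite{CLS} proved that it yields a smooth minimal hypersurface for generic metrics of positive Ricci curvature in dimension $8$. See \cite{Gen} for the existence of a smooth one in dimensions $9$ to $11$. Our second result shows that the width need not be attained by a smooth hypersurface once genericity is dropped.

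\begin{theorem}\label{main2}
For the metric of Theorem~\ref{main1}, the width is equal to $\mathcal H^{n-1}(\Sigma)$. Every smooth closed embedded minimal hypersurface has area strictly larger than the width.
\end{theorem}

The proof relies on the fact that $C$ is strictly stable and strictly minimizing in the sense of Hardt and Simon \cite{HS}. In dimension $8$ the margin is narrow: it comes down to $49>48$. We shrink the orbits $S^3\times S^3$ of the symmetry group so slowly that this margin is preserved, but over so many scales that the orbits become very small. Competitors which cut the orbits, such as hyperplanes, are then too expensive. What remains is a weighted problem in two dimensions, which we solve by a calibration adapted to each competitor.

Several ingredients come from earlier work. Calibrations which are not divergence free were used for $C$ by De Philippis and Paolini \cite{DP}. Slowly varying cones appear in Colding and Naber \cite{CN}, and minimizing hypersurfaces in complete manifolds of nonnegative curvature in Ding, Jost and Xin \cite{DJX}. The slicing follows the functional approach to isoperimetry of Bobkov \cite{Bob}, Bobkov and Houdr\'e \cite{BH} and Barthe and Maurey \cite{BM}. The principle that minimizers do not cut a small factor goes back to Duzaar and Steffen \cite{DS}.

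\begin{remark}
Our metrics are highly collapsed, and the construction does not produce convex domains of Euclidean space. It therefore leaves the following two questions open.
\end{remark}

{\bf The pinched case:} {\em Can a solution of (\ref{iso}) be singular in a strictly $1/4$-pinched manifold of dimension $8$?}

\medskip
{\bf Convex bodies in dimension $8$:} {\em Can an isoperimetric hypersurface in a convex body of $\mathbb R^8$ have an interior singular point?}

\section{Plan of the paper}

The metrics are defined in section 3, where we check that their curvature operator is positive. In section 4, we write the perimeter in coordinates adapted to the symmetries and estimate the weights which appear. Section 5 contains two elementary inequalities for the model problem. We use them in section 6 to prove a quantitative isoperimetric inequality in the orbit space. Theorem~\ref{main1} is proved in section 7 and Theorem~\ref{main2} in section 8.

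\section{The geometry of the metrics}\label{se:3}

We fix $n=8+k$ with $k\geq0$. The construction depends on a large integer $j$, and we set $\delta:=1/j$. We write $o(1)$ for any quantity which tends to $0$ as $j\to\infty$, uniformly in all variables other than $n$.

Define
\[
A(s):=s\,(1+j^{2j}s^2)^{-\delta/2},\qquad
\lambda(s):=\frac{sA'(s)}{A(s)}=1-\delta\,\frac{j^{2j}s^2}{1+j^{2j}s^2}.
\]
For $s>0$,
\begin{equation}
1-\delta\leq\lambda\leq1,\qquad 0\leq-s\lambda'\leq\frac\delta2,\qquad A(1)\leq\delta.
\label{eq:A}
\end{equation}
The function $A'=\lambda\,(A/s)$ is a product of two positive decreasing functions. Hence $A$ is increasing and concave, with $0<A'\leq1$.

Let $N$ be $\mathbb R^4$ with the metric $ds^2+A(s)^2g_{S^3}$, where $s=|x|$. This metric is real analytic, since $A/s$ is an analytic function of $s^2$ equal to $1$ at the origin. The eigenvalues of its curvature operator are $-A''/A\geq0$ and $(1-A'^2)/A^2\geq0$.

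On the Riemannian product $X:=N\times N\times\mathbb R^{k+1}$, with points $(x_1,x_2,x_3)$, we set
\[
s:=|x_1|,\qquad t:=|x_2|,\qquad r:=\sqrt{s^2+t^2},\qquad\Phi(r):=\frac{r^2+j\,r^{2j}}{1+j}.
\]
Our manifold, with the metric $g$ induced by $X$, and our domain are
\[
M:=\{\Phi(r)+\delta^{-2}|x_3|^2=1\}\subset X,\qquad E:=M\cap\{s>t\}.
\]
In the Euclidean coordinates $(x_1,x_2,x_3)$, $M$ is the boundary of an analytic convex body, so it is diffeomorphic to $S^n$.

\begin{proposition}\label{pr:curv}
For $j\geq2$, the metric $g$ has positive curvature operator.
\end{proposition}

\begin{proof}
On $N$, the Hessian of $s^2/2$ is $ds^2+\lambda A^2g_{S^3}$, which is positive definite. So $r^2$ has positive definite Hessian on $N\times N$. Since $\Phi$ is a convex function of $r^2$ with positive derivative, the function defining $M$ has positive definite Hessian on $X$. The shape operator $\mathcal S$ of $M$ is therefore definite. By the Gauss equation, the curvature operator of $M$ is the sum of $\Lambda^2\mathcal S>0$ and of the restriction of the curvature operator of $X$, which is nonnegative.
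\end{proof}

The exchange of $x_1$ and $x_2$ is an isometry which preserves $\Sigma=M\cap\{s=t\}$ and exchanges its two sides. So $E$ has half of the volume. The hypersurface $\Sigma$ is smooth where $r>0$, and it is minimal there by (\ref{eq:log}) below. Near the sphere $\{r=0\}\simeq S^k$, we can use $(x_1,x_2,x_3/|x_3|)$ as coordinates, and $\Sigma$ then becomes $C\times S^k$. Along that sphere, $g$ is the product of the Euclidean metric of $\mathbb R^8$ and a round metric. This proves (ii) in Theorem~\ref{main1}.

\section{Local coordinates and expression of the perimeter}

\subsection{The coordinates}
We write $s=r\cos\theta$, $t=r\sin\theta$ and $\rho:=|x_3|=\delta\sqrt{1-\Phi(r)}$. When $k\geq1$, the point $(r,\rho)$ describes a plane curve from $(0,\delta)$ to $(1,0)$. When $k=0$, we use instead the curve described by $(r,x_3)$, which goes from $(0,\delta)$ through $(1,0)$ to $(0,-\delta)$. Let $\ell\in(0,L)$ be the arc length of this curve, so that $|dr/d\ell|\leq1$.

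Set $B:=(0,L)\times(0,\pi/2)$. Set $Y:=S^3\times S^3\times S^k$ if $k\geq1$, and $Y:=S^3\times S^3$ if $k=0$. In both cases $Y$ is connected. Up to a closed set of codimension at least $2$, $M$ is $B\times Y$ with the metric
\[
g=d\ell^2+r^2d\theta^2+A(s)^2g_{S^3}+A(t)^2g_{S^3}+\rho^2g_{S^k},
\]
the last term being absent when $k=0$. In these coordinates, $E=\{\theta<\pi/4\}$.

Define
\[
\alpha(r):=A(r/\sqrt2)^6,\qquad
\omega_r(\theta):=\frac{A(r\cos\theta)^3A(r\sin\theta)^3}{\alpha(r)},\qquad
w(\ell):=\frac{\alpha(r)\rho^k}{\int_0^L\alpha\rho^k\,d\ell}.
\]
From now on, all volumes and perimeters are divided by $\mathcal H^{n-1}(\Sigma)$. Then
\[
P(E)=\int_0^Lw\,d\ell=1,
\]
and the volume element is $r\,w\,\omega_r\,d\ell\,d\theta\,d\zeta$, where $d\zeta$ is the uniform probability measure on $Y$. For $F\subset B$, we set
\[
V(F):=\int_Fr\,w\,\omega_r\,d\ell\,d\theta,\qquad
P_B(F):=\int_Br\,w\,\omega_r\,\big|(D_\ell1_F,\ r^{-1}D_\theta1_F)\big|.
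\]

We use the slicing theory and the chain rule for $BV$ functions, for which we refer to \cite{AFP}. We also use the following form of the Cauchy--Schwarz inequality. If $\mu=(\mu_1,\mu_2)$ is an orthogonal splitting of a vector valued measure and $q$ is a Borel function with values in $[0,1]$, then
\begin{equation}
|\mu|\geq\sqrt{1-q^2}\,|\mu_1|+q\,|\mu_2|.
\label{eq:CS}
\end{equation}

\subsection{The angular weight}
For $r\in(0,1]$, we define
\[
\kappa(r):=\int_0^{\pi/2}\omega_r\,d\theta,\qquad
\xi_r(\theta):=\frac2{\kappa(r)}\int_{\pi/4}^\theta\omega_r\in[-1,1],\qquad
J_r(\xi_r(\theta)):=\omega_r(\theta).
\]
The flat model corresponds to $A(s)=s$. With $\phi:=\theta-\pi/4$, its weight is $\omega_0=\cos^32\phi$ and has mass $2/3$. Its coordinate $\xi_0$ and its profile $J$ are given by
\[
\xi_0=\tfrac32\sin2\phi-\tfrac12\sin^32\phi,\qquad J(\xi_0)=\cos^32\phi.
\]
Writing $u=\sin^22\phi$, we find $J^2-1+\frac43\xi_0^2=u^2-\frac23u^3\geq0$. Taking also $u=1/4$, we obtain
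\begin{equation}
J(\xi)^2\geq1-\tfrac43\,\xi^2,\qquad J\big(\tfrac{11}{16}\big)=\tfrac{3\sqrt3}8.
\label{eq:J}
\end{equation}
Finally, we set $T(\xi):=1-|\xi|$.

\begin{lemma}\label{le:ang}
The functions $J$ and $J_r$ are even and concave, equal to $1$ at $0$ and to $0$ at $\pm1$. Moreover,
\begin{equation}
\kappa=\tfrac23+o(1),\qquad J_r(\xi)\geq J(\xi)-o(1)\,\xi^2,
\label{eq:ang1}
\end{equation}
and, for $j$ large,
\begin{equation}
\min(|\xi|,1-|\xi|)\leq2\,(J_r-T)(\xi),\qquad
|r\,\partial_r\xi_r|\leq12\,\delta\,(J_r-T)(\xi_r).
\label{eq:ang2}
\end{equation}
\end{lemma}

\begin{proof}
The function $\log A$ is concave and increasing, and $\cos$ and $\sin$ are concave on $(0,\pi/2)$. So $\log\omega_r$ is concave. Since $J_r'(\xi_r)=\frac\kappa2\,\partial_\theta\log\omega_r$, the function $J_r$ is concave. The same argument applies to $J$.

We have
\begin{equation}
-\tfrac13\,\partial_\theta\log\omega_r=\lambda(s)(\tan\theta-\cot\theta)+(\lambda(s)-\lambda(t))\cot\theta,
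\label{eq:log}
\end{equation}
which vanishes at $\theta=\pi/4$. For $\theta\geq\pi/4$, (\ref{eq:A}) gives
\[
0\leq\lambda(s)-\lambda(t)\leq\tfrac\delta2\log\tan\theta\leq\tfrac\delta4(\tan\theta-\cot\theta).
\]
Since $\tan\theta-\cot\theta=2\tan2\phi$, integration and symmetry yield
\[
(\cos2\phi)^{3+3\delta}\leq\omega_r\leq(\cos2\phi)^{3-3\delta}.
\]
It follows that, for an absolute constant $c$,
\[
|\omega_r-\omega_0|\leq c\,\delta\phi^2,\qquad|\kappa-\tfrac23|\leq c\,\delta,\qquad|\xi_r-\xi_0|\leq c\,\delta|\phi|,\qquad|\phi|\leq c\,|\xi_r|.
\]
The function $J$ is continuous on $[-1,1]$, and it is smooth and even near $0$. Hence $|J(\xi_r)-J(\xi_0)|\leq o(1)\,\xi_r^2$, and (\ref{eq:ang1}) follows.

By (\ref{eq:J}) and (\ref{eq:ang1}), $J_r(1/2)\geq3/4$ for $j$ large. By concavity, $J_r\geq1-\xi/2$ on $[0,\frac12]$ and $J_r\geq\frac32(1-\xi)$ on $[\frac12,1]$. This is the first inequality in (\ref{eq:ang2}).

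Next, $r\,\partial_r\log(A(s)^3A(t)^3)=3(\lambda(s)+\lambda(t))$ lies in $[6-6\delta,6]$. Therefore $|r\,\partial_r\partial_\theta\xi_r|\leq6\delta\,\partial_\theta\xi_r$. As $\partial_r\xi_r$ vanishes at $\theta=0$, $\pi/4$ and $\pi/2$, we get $|r\,\partial_r\xi_r|\leq6\delta\min(|\xi_r|,1-|\xi_r|)$. The second inequality follows from the first.
\end{proof}

\subsection{The radial weight}
Set $r_*:=1$ if $k=0$ and $r_*:=1-j^{-1/2}$ if $k\geq1$. Let $\ell_*$ be the point where $r=r_*$. We split $(0,L)$ into $I_1:=(0,\ell_*)$ and $I_2:=[\ell_*,L)$, and we define
\[
p(\ell):=\int_0^\ell w\quad\text{on }I_1,\qquad
p(\ell):=\int_\ell^Lw\quad\text{on }I_2,\qquad
\varphi:=\Big(\frac p{\int_{I_i}w}\Big)^{1/7}\quad\text{on }I_i.
\]
The function $\varphi$ is continuous, takes values in $[0,1]$, and $\varphi(\ell_*)=1$. We write $\|\cdot\|$ for the norm of $L^2(w\,d\ell)$. A change of variable gives $\|\varphi\|^2=7/9$ and $\int\varphi\,w\,d\ell=7/8$.

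\begin{lemma}\label{le:rad}
We have $7p\leq(1+o(1))\,r\,w$ on $(0,L)$, and $\|\varphi-r\|=o(1)$. In particular, $V(B)=\frac7{12}+o(1)$.
\end{lemma}

\begin{proof}
By (\ref{eq:A}), $6-6\delta\leq r\alpha'/\alpha\leq6$. On $I_1$, the function $r$ is increasing, $d\ell\leq dr+|d\rho|$, and $\delta-\rho\leq\delta\,\Phi(r)\leq\delta r$. Hence
\[
\frac{r\,\alpha(r)}7\leq\int_0^\ell\alpha\,d\ell\leq\Big(\frac1{7-6\delta}+\delta\Big)\,r\,\alpha(r).
\]
We also have $\rho^k=(1+o(1))\,\delta^k$ on $I_1$, because $\Phi(r_*)=o(1)$ when $k\geq1$. So $7p=(1+o(1))\,r\,w$ on $I_1$. Up to a factor $1+o(1)$, the function $\varphi^7$ then lies between $(r/r_*)^7$ and $(r/r_*)^{7-6\delta}$. Thus $\varphi=r+o(1)$ on $I_1$.

If $k=0$, the same estimates hold on $I_2$ by symmetry. If $k\geq1$, the length of $I_2$ is at most $j^{-1/2}+\delta$. On $I_2$, the function $\rho$ decreases and $\alpha$ varies by a factor at most $2$. Therefore $p\leq o(1)\,w$ on $I_2$. The estimate on $I_1$ shows that $w(\ell_*)$ is bounded, so $\int_{I_2}w=o(1)$. This proves the first two assertions. The last one follows from $V(B)=\int r\kappa\,w\,d\ell$.
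\end{proof}

\section{Analysis of the model problem}

\subsection{Isoperimetry on an interval}
The first lemma is classical \cite{Bob}, and we recall its proof.

\begin{lemma}\label{le:bob}
Let $h$ be continuous, even and concave on $[-1,1]$, with $h(\pm1)=0$. Let $U\subset(-1,1)$ be a locally finite union of intervals, of total length $1+v$. Then
\[
\sum_{\xi\in\partial U\cap(-1,1)}h(\xi)\geq h(v).
\]
\end{lemma}

\begin{proof}
The function $\tilde h(a):=h(a-1)$ is subadditive on $[0,2]$, and $\tilde h(2-a)=\tilde h(a)$. For $0\leq a<b\leq2$, we get $\tilde h(b-a)=\tilde h(a+2-b)\leq\tilde h(a)+\tilde h(b)$. We sum over the components of $U$ and use subadditivity once more.
\end{proof}

\subsection{The pointwise inequality}
Set
\[
z_1:=\frac2{\sqrt3},\qquad\gamma:=\frac1{2\sqrt3},\qquad a(z):=J(z/z_1)\quad\text{for }|z|\leq z_1.
\]
By (\ref{eq:J}) and the concavity of $J$,
\begin{equation}
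a(z)\geq\sqrt{1-z^2}\quad\text{if }|z|\leq1,\qquad
a(z)\geq\tfrac95(z_1-z)\quad\text{if }\tfrac45\leq z\leq z_1.
\label{eq:a}
\end{equation}
The second bound is the chord from $z=\frac{11}{16}z_1<\frac45$ to $z=z_1$. We also define
\[
Q(y):=\max\big(-\tfrac23,\min(y,\tfrac23)\big),\qquad\Psi(y):=\int_0^yQ.
\]
The next lemma is where the strict minimality of $C$ and the volume constraint enter.

\begin{lemma}\label{le:G}
There is an absolute constant $c_0\in(0,1)$ such that, for all $z,\sigma\in[-z_1,z_1]$ and with $y:=z-\sigma$,
\[
G(z,\sigma):=a(z)\sqrt{1-Q(y)^2}+7\gamma\,\Psi(y)-\gamma\,\sigma\,Q(y)+(1+\gamma)\,\sigma z-1\ \geq\ c_0\,(z^2+\sigma^2).
\]
\end{lemma}

\begin{proof}
The function $G$ is continuous and $G(-z,-\sigma)=G(z,\sigma)$. It is enough to prove the inequality near the origin and to show that $G>0$ elsewhere.

When $|y|\leq\frac23$, we set $b:=\sqrt{1-y^2}\geq\sqrt5/3$. Then
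\[
G=\big(\tfrac72\gamma-1\big)\,y^2+H,\qquad H:=a(z)\,b+yz-1+(1+\gamma)\,\sigma^2.
\]
The first coefficient is positive, since $(\frac72\gamma)^2=\frac{49}{48}$.

\smallskip
{\em Case 1: $|y|\leq\frac23$ and $|z|\leq\frac45$.} Set $a_0:=\sqrt{1-z^2}\geq\frac35$. We have
\[
1-a_0b-yz=\tfrac12\sigma^2+\tfrac12(a_0-b)^2,\qquad
|a_0-b|=\frac{|y+z|}{a_0+b}\,|\sigma|\leq1.1\,|\sigma|.
\]
By (\ref{eq:a}), $H\geq(\frac12+\gamma-0.605)\,\sigma^2\geq\sigma^2/6$. This proves the inequality in this region, which is a neighborhood of the origin.

\smallskip
{\em Case 2: $|y|\leq\frac23$ and $z\geq\frac45$.} We use (\ref{eq:a}), $z=y+\sigma$ and $1+\gamma>\frac97$, and then minimize in $\sigma$:
\begin{align*}
H&\geq\tfrac95(z_1-y)\,b-b^2-\sigma\big(\tfrac95b-y\big)+\tfrac97\sigma^2\\
&\geq\tfrac95z_1b-1.63\,b^2-1.1\,yb-\tfrac7{36}\,y^2.
\end{align*}
Observe that $\frac95z_1>2.075$ and $|y|\leq0.9\,b$. If $y\leq0$, we get $H\geq2b-1.63\,b^2>0$. If $y\geq0$, we use $4b+3y\leq5$ to get $2.075\,b\geq1.66\,b^2+1.245\,yb$. Hence
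\[
H\geq0.03\,b^2+0.145\,yb-\tfrac7{36}\,y^2\geq0.03\,b\,(b-y)>0.
\]

\smallskip
{\em Case 3: $y\geq\frac23$.} This region is a triangle, and $G>0$ on its side $y=\frac23$ by the previous cases. In the triangle, $G$ is affine in $\sigma$ for fixed $z$. So we only need to consider the side $\sigma=-z_1$. On that side, $G$ is concave in $z$. One endpoint has $y=\frac23$, and at the other one
\[
G(z_1,-z_1)=1-\tfrac{26}9\,\gamma>0.
\]
The remaining cases follow by symmetry.
\end{proof}

\section{The isoperimetric inequality in the orbit space}

In this section, $F\subset B$ satisfies $P_B(F)<\infty$ and $j$ is large. For almost every $\ell$, the slice $F_\ell\subset(0,\pi/2)$ is a locally finite union of intervals. We denote by $\xi_i\in(-1,1)$ the images of its boundary points under $\xi_r$, and we set
\[
S(\ell):=\sum_iJ_r(\xi_i),\qquad
v(\ell):=\int_{F_\ell}\partial_\theta\xi_r\,d\theta-1\in[-1,1],\qquad
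m:=\frac{V(F)}{V(B)}-\frac12.
\]
The $\theta$-component of the perimeter projects to the measure $S\,w\,d\ell$ on $(0,L)$. Moreover,
\begin{equation}
2\,V(B)\,m=\int_0^Lr\kappa\,v\,w\,d\ell.
\label{eq:vol}
\end{equation}
Applying Lemma~\ref{le:bob} to $J_r$ and to $T$, and using $J_r\leq1$, we get
\begin{equation}
S\geq J_r(v),\qquad\sum_i(J_r-T)(\xi_i)\leq S-T(v)\leq S-J_r(v)+|v|.
\label{eq:S}
\end{equation}

\subsection{Reduction to one variable}

\begin{lemma}\label{le:slice}
The function $v$ has locally bounded variation and $\int r\,w\,|Dv|<\infty$. For every Borel function $q:(0,L)\to[0,\frac23]$,
\[
P_B(F)\geq\int_0^L\Big(\sqrt{1-q^2}\,J_r(v)-6\delta\,q\,|v|\Big)\,w\,d\ell+\frac12\int_0^Lq\,r\kappa\,w\,|Dv|.
\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the projection on $(0,L)$ of the measure $r\,w\,\omega_r|D_\ell1_F|$. We differentiate the definition of $v$. The distribution $Dv$ is the sum of the projection of $\frac2\kappa\,\omega_rD_\ell1_F$ and of the function
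\[
\frac{dr}{d\ell}\int_{F_\ell}\partial_r\partial_\theta\xi_r\,d\theta.
\]
Since $\partial_r\xi_r$ vanishes at $0$ and $\pi/2$, this last integral is a signed sum of the values of $\partial_r\xi_r$ at the boundary points of $F_\ell$. By (\ref{eq:ang2}), (\ref{eq:S}) and $\kappa\leq1$,
\[
\tfrac12\,r\kappa\,w\,|Dv|\leq\mathcal R+6\delta\,\big(S-J_r(v)+|v|\big)\,w\,d\ell.
\]
The right hand side has finite mass. On the other hand, (\ref{eq:CS}) gives
\[
P_B(F)\geq\int\sqrt{1-q^2}\,S\,w\,d\ell+\int q\,d\mathcal R.
\]
We combine the two inequalities. The nonnegative quantity $S-J_r(v)$ appears with the coefficient $\sqrt{1-q^2}-6\delta q\geq0$, so it can be dropped.
\end{proof}

\subsection{The quantitative inequality}

\begin{proposition}\label{pr:base}
There is an absolute constant $K$ such that, for $j$ large and for all $F\subset B$,
\[
P_B(F)\geq1+\frac{c_0}2\,\|v\|^2-K\,m^2.
\]
\end{proposition}

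\begin{proof}
We set
\[
z:=z_1v,\qquad\beta:=z(\ell_*^-),\qquad\sigma:=\beta\,\varphi,\qquad y:=z-\sigma.
\]
Then $z$ and $\sigma$ take values in $[-z_1,z_1]$, and $y(\ell_*^-)=0$. By the chain rule,
\[
D\big(\Psi(y)\big)=\bar Q\,Dz-Q(y)\,\sigma'\,d\ell,
\]
where $\bar Q$ is a Borel function with $|\bar Q|\leq\frac23$, which is equal to $Q(y)$ except at the jump points of $z$.

On $I_1$ we have $p'=w$ and $p\,\sigma'=\frac17\sigma w$. On $I_2$ both identities hold with the opposite sign. The function $\Psi(y)$ is bounded and its left limit at $\ell_*$ is $0$, while $p$ tends to $0$ at both ends of $(0,L)$. Integrating by parts on $I_1$ and on $I_2$, we therefore obtain
\[
\int_0^L\Big(\Psi(y)-\tfrac17\,\sigma\,Q(y)\Big)\,w\,d\ell
=-\int_{I_1}p\,\bar Q\,Dz+\int_{I_2}p\,\bar Q\,Dz
\leq\int_0^Lp\,|\bar Q|\,|Dz|.
\]
By Lemma~\ref{le:rad} and (\ref{eq:ang1}),
\[
\tfrac12\,r\kappa\,w\,|Dv|\geq(7\gamma-o(1))\,p\,|Dz|.
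\]

We now apply Lemma~\ref{le:slice} with $q=|\bar Q|$, and use (\ref{eq:ang1}) to replace $J_r(v)$ by $a(z)$. The quantities $v^2$, $|v\,Q(y)|$, $\Psi(y)$ and $|\sigma\,Q(y)|$ are all bounded by a constant times $z^2+\sigma^2$. Hence
\[
P_B(F)\geq\int_0^L\Big(1+G(z,\sigma)-(1+\gamma)\,\sigma z-o(1)\,(z^2+\sigma^2)\Big)\,w\,d\ell.
\]
Lemma~\ref{le:G} then gives
\[
P_B(F)\geq1+(c_0-o(1))\Big(\|z\|^2+\tfrac79\beta^2\Big)-(1+\gamma)\,\beta\int_0^L\varphi\,z\,w\,d\ell.
\]
Since $\|\varphi-\frac32r\kappa\|=o(1)$, it follows from (\ref{eq:vol}) and Lemma~\ref{le:rad} that
\[
\Big|\int_0^L\varphi\,z\,w\,d\ell\,\Big|\leq3\,|m|+o(1)\,\|z\|.
\]
We conclude by Young's inequality and $\|z\|\geq\|v\|$.
\end{proof}

\section{The proof of Theorem~\ref{main1}}

It remains to prove (i) for $j$ large. Let $F\subset M$ be a set of finite perimeter with half of the volume. For almost every $\zeta\in Y$, the slice $F_\zeta\subset B$ satisfies $P_B(F_\zeta)<\infty$. We denote by $v_\zeta$ and $m(\zeta)\in[-\frac12,\frac12]$ the quantities associated to it in section 6. The volume constraint reads $\int_Ym\,d\zeta=0$.

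We split the perimeter measure of $F$ into its components along $B$ and along $Y$. The first one projects on $Y$ to $P_B(F_\zeta)\,d\zeta$. For the second one, the radii $A(s)$, $A(t)$ and $\rho$ are all at most $\delta$, and $V(B)\geq\frac12$. So $m\in BV(Y)$, and the projection of this component is at least $\frac1{2\delta}|Dm|$. Here $|Dm|$ is computed with the product of the unit round metrics and the measure $d\zeta$.

Let $m_0$ be a median of $m$, and set $f:=\frac12(m-m_0)\,|m-m_0|$. By the chain rule, $Df=q\,Dm$ for a Borel function $q:Y\to[0,1]$ which is equal to $|m-m_0|$ almost everywhere. Since $0$ is a median of $f$ and $Y$ is connected, the $L^1$ Poincar\'e inequality gives
\[
\int_Yq\,|Dm|=|Df|(Y)\geq c_Y\int_Yq^2\,d\zeta,
\]
where $c_Y>0$ depends only on $n$. Also $\int m^2\,d\zeta\leq\int q^2\,d\zeta$, because $m$ has mean zero.

We use (\ref{eq:CS}), Proposition~\ref{pr:base} and $\|v_\zeta\|\leq1$ to obtain
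\begin{align*}
P(F)&\geq\int_Y(1-q^2)\,P_B(F_\zeta)\,d\zeta+\frac1{2\delta}\int_Yq\,|Dm|\\
&\geq1+\frac{c_0}2\int_Y\|v_\zeta\|^2\,d\zeta+\Big(\frac{c_Y}{2\delta}-2-K\Big)\int_Yq^2\,d\zeta.
\end{align*}
We fix $j$ so large that the last coefficient is positive. Then $P(F)\geq1=P(E)$, so $E$ is a minimizer.

Assume now that $P(F)=1$. Then $v_\zeta(\ell)=0$ for almost every $(\ell,\zeta)$. By (\ref{eq:S}), the corresponding slices satisfy $S\geq1+\sum_i(J_r-T)(\xi_i)$. Therefore
\[
1=P(F)\geq\int_Y\int_0^LS\,w\,d\ell\,d\zeta\geq1.
\]
Equality in the first inequality forces the derivatives of $1_F$ in $\ell$ and $\zeta$ to vanish. Since $(0,L)\times Y$ is connected, $1_F$ depends only on $\theta$. Equality in the second one, together with (\ref{eq:ang2}), shows that the only boundary point of a slice is $\theta=\pi/4$. Thus $F$ is $E$ or its complement, and Theorem~\ref{main1} is proved. \qed

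\section{The proof of Theorem~\ref{main2}}

We keep the normalization $P(E)=1$. Every sweepout contains a set with half of the volume, so $W\geq1$ by Theorem~\ref{main1}. The sets $\{\theta<\theta_0\}$, for $\theta_0\in[0,\pi/2]$, form a sweepout. Their perimeter is $\int_0^Lw\,\omega_r(\theta_0)\,d\ell$, which is at most $1$ because $\omega_r\leq1$. Hence $W=1$.

Let $\Gamma$ be a smooth closed embedded minimal hypersurface. Passing to a component, we may assume that it is connected. Since $M$ is a sphere, $\Gamma$ bounds a domain $F_0$. Let $d$ be the signed distance to $\Gamma$, negative in $F_0$, and set $F_\tau:=\{d<\tau\}$. Choose $\mu>0$ such that ${\rm Ric}\geq(n-1)\mu^2$. The Heintze--Karcher comparison \cite{HK}, applied to a hypersurface with zero mean curvature, gives
\[
P(F_\tau)\leq\cos^{n-1}(\mu\tau)\,P(F_0)
\]
for $|\tau|<\frac\pi{2\mu}$, and it shows that $|d|\leq\frac\pi{2\mu}$ on $M$.

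There is a value of $\tau$ in this range for which $F_\tau$ has half of the volume. If $\tau\neq0$, then $P(F_0)>P(F_\tau)\geq1$. If $\tau=0$, then $F_0$ is neither $E$ nor its complement, because $\Gamma$ is smooth and $\Sigma$ is not. So $P(F_0)>1$ by Theorem~\ref{main1}. In both cases, the area of $\Gamma$ is strictly larger than the width. \qed

\end{document}
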